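# The Schrödinger bridge problem with incomplete information in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cost of computing a discrete Schrödinger bridge when the mass is prescribed on an arbitrary set of states and times. For a given prior, the bridge can be computed to accuracy $\varepsilon$ in relative entropy with $m\,\mathrm{polylog}(mB/\varepsilon)$ operations. Here $m$ is the number of nonzero transitions over the horizon, and $B$ bounds the logarithms of their weights. The bound involves no spectral gap, condition number or regularity assumption, and it is new already for two full marginals. The method reduces the problem to polylogarithmically many minimum-cost flow computations, using a sparse graph whose distances approximate the logarithms of all absorption probabilities of a Markov chain. When the initial distribution is unknown, as in contamination source identification, we obtain the same bound with an additional factor $1/\varepsilon$. We also show that high accuracy in that case is as hard as linear programming.

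## I. Introduction

The Schrödinger bridge problem asks for the evolution of a population of particles that agrees with given observations and is closest, in relative entropy, to a prior Markov model. With finitely many states and two observed marginals, it amounts to scaling the multi-step transition matrix [3].

In networked systems one often measures only a few states, at many times. This version was studied for water networks in [2] with a known initial distribution, and related formulations appear in [4], [5]. Mascherpa, Molnö, Kallesøe and Karlsson [1] treat the initial distribution as unknown. Each step of their proximal method is a bridge problem with a fixed prior, solved by Sinkhorn-type sweeps. They prove convergence and report $10^3$–$10^4$ iterations on networks with about sixty states, but they give no bound on the cost.

The natural measure of size is the number $m$ of nonzero transitions, summed over time. It is both the cost of one sweep and the size of the solution. Sinkhorn-type methods exploit the Markov structure, but their iteration bounds are polynomial in $1/\varepsilon$ or depend on the conditioning of the instance [6], [7]. General methods for maximum entropy problems reach high accuracy at a cost that is a higher polynomial in the size [8].

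Faster methods exist for an *explicitly given* matrix. It can be scaled in nearly linear time, up to a factor that depends on the condition number of the scaling [9], [10]. Network flows, used for scaling already in [24], give almost linear time without that factor [11]. These results do not cover a Markov chain. Its multi-step kernel can have $n^2$ entries even when the transitions are sparse, and computing the kernel takes $n$ forward passes. Nor is the path entropy a separable convex function of the edge flows, since it has a concave term at every node. To our knowledge, no algorithm of cost $m^{1+o(1)}\mathrm{polylog}(1/\varepsilon)$ was known, even for two full marginals.

The contributions of this work are the following.

1. We solve the bridge problem with any pattern of observed states, on any weighted acyclic graph, to high accuracy in nearly linear time (Theorem 1). This covers the classical bridge, the problem of [2], and the proximal step of [1].
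2. We show that the negative logarithms of all absorption probabilities of a Markov chain on an acyclic graph are, up to a logarithmic factor and an additive constant, distances in a graph of nearly linear size (Proposition 2). This removes the condition number.
3. For the unknown-source problem of [1], we give an algorithm of cost nearly $m/\varepsilon$ (Theorem 2). We show that nearly linear time with polylogarithmic dependence on $\varepsilon$ would give the same for general linear programs (Theorem 3).

Section II collects the background. Section III states the main theorem and reduces it to an implicit scaling problem, which Section IV solves. Section V treats source identification, and Section VI concludes. The two sparse constructions are proved in the appendices.

## II. Background

### A. Notation

For nonnegative arrays, $|p|$ denotes total mass and
$$\mathcal D(p|q)=\sum_i\Big(p_i\log\frac{p_i}{q_i}-p_i+q_i\Big).$$
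Aggregating entries does not increase $\mathcal D$. This fact, together with $\mathcal D(p|q)\ge\sum_i(\sqrt{p_i}-\sqrt{q_i})^2$, gives
$$|q|\le 2\big(|p|+\mathcal D(p|q)\big),\qquad \|p-q\|_1^2\le 2(|p|+|q|)\,\mathcal D(p|q). \tag{1}$$
The letters $c$ and $C$ denote absolute positive constants. We count operations on real numbers: arithmetic, comparisons, $\exp$, $\log$, uniform random draws, and rounding of numbers of magnitude $(mB/\varepsilon)^{O(1)}$. Bit complexity is not analyzed.

### B. The Schrödinger bridge problem

Let $A_0,\dots,A_{T-1}$ be stochastic $n\times n$ matrices. An initial distribution $\mu\ge0$ defines a prior measure $R_\mu$ on trajectories. Suppose that masses $\rho_{t,i}$ are observed at some pairs $(t,i)$. The problem of [1] is
$$\mathcal J^*=\min_{M_0,\dots,M_{T-1}\ge0}\ \sum_{t=0}^{T-1}\mathcal D\big(M_t\,|\operatorname{diag}(M_t\mathbf 1)A_t\big), \tag{2}$$
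subject to $M_t\mathbf 1=M_{t-1}^\top\mathbf 1$ and to agreement of these marginals with $\rho$.

Let $Q$ be a measure on trajectories with initial marginal $Q_0$ and two-time marginals $M_t$. By the chain rule, $\mathcal D(Q|R_\mu)$ is at least $\mathcal D(Q_0|\mu)$ plus the objective in (2), with equality for Markov $Q$. Hence
$$\mathcal J^*=\inf_{\mu\ge0}f(\mu),\qquad f(\mu):=\min\{\mathcal D(Q|R_\mu): Q\text{ agrees with }\rho\}. \tag{3}$$
The inner minimization is the bridge problem with a given prior.

### C. Graph algorithms

We use four known results.

**(G1) Minimum-cost flow.** Consider a directed graph with $s$ nodes and arcs, in which one node has potential zero. A *potential problem* is
$$\min_\delta\ \sum_v g_v\delta_v+\sum_{a=(u,v)}c_a(\delta_u-\delta_v-b_a)_+ ,$$
where $c_a\in[0,\infty]$ and $c_a=\infty$ denotes a hard constraint. It is the linear programming dual of a minimum-cost flow problem with costs $b$ and capacities $c$. Suppose that the optimum is finite and that the finite data are integers of magnitude at most $U$. Infinite capacities can then be replaced by $O(sU)$, and an optimal $\delta$ can be found in expected time $s\,\mathrm{polylog}(sU)$ [12, Thm. 2.1]. The algorithm of [13], followed by one shortest path computation [14], gives $s^{1+o(1)}\mathrm{polylog}\,U$.

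**(G2) Expander decomposition** [15]. Given an unweighted graph with $s$ edges and $\varphi\in(0,1)$, one can partition its nodes in time $O(\varphi^{-1}s\log^4s)$. With high probability, every part induces a graph of conductance at least $\varphi$, and $O(\varphi s\log^3s)$ edges join different parts.

**(G3) Cheeger's inequality.** In a graph of conductance at least $\varphi$,
$$\sum_{uv}|X_u-X_v|^2\ge\tfrac{\varphi^2}{2}\min_y\sum_u\deg(u)|X_u-y|^2 .$$

**(G4) Matrix Hoeffding inequality** [16]. The average of $k$ independent centered $d_1\times d_2$ matrices of norm at most $2$ has norm above $\theta$ with probability at most $(d_1+d_2)e^{-k\theta^2/32}$.

## III. Problem Formulation and Properties

Let $G$ be a directed acyclic graph with $m$ edges and weights $a_e>0$, in which every node lies on a path from a node $o$ to a node $o'$. The prior gives such a path $\gamma$ the mass $R(\gamma)=\prod_{e\in\gamma}a_e$. For a measure $Q$ on these paths, $Q[v]$ denotes the mass passing through $v$. Given a set $S$ of interior nodes and $\rho\in\mathbb R^S_{\ge0}$, we consider
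$$\min_{Q\ge0}\ \mathcal D(Q|R)\qquad\text{subject to}\quad Q[v]=\rho_v,\quad v\in S. \tag{4}$$
We assume that (4) is feasible and denote its unique minimizer by $Q^*$. We look for a solution of the form
$$Q_\lambda(\gamma)=R(\gamma)\exp\Big(\sum_{v\in\gamma\cap S}\lambda_v\Big).$$
This measure is Markov, and one forward and one backward pass give all its edge flows. When $\rho_v=0$ we put $\lambda_v=-\infty$, that is, we delete $v$ and every node that no longer lies on a path. Expanding the definitions shows that
$$\mathcal D(Q|Q_\lambda)-\mathcal D(Q|R)\ \text{ has the same value for all feasible }Q. \tag{5}$$

**Theorem 1.** *Let $B\ge1$ bound $|\log a_e|$ and $|\log|\rho||$, let $\varepsilon\in(0,1/2]$, and put $\Lambda=\log(mB/\varepsilon)$. There is a randomized algorithm that, with probability at least $1-e^{-\Lambda}$, returns $\lambda$ such that*
$$\mathcal D(Q^*|Q_\lambda)\le\varepsilon|\rho| .$$
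*It uses $m\Lambda^{O(1)}$ operations and solves $O(\Lambda^4)$ potential problems, each of size $m\Lambda^{O(1)}$ with integer data of magnitude $e^{O(\Lambda)}$. Its expected cost is therefore $m\Lambda^{O(1)}$ with the solver of [12], and $m^{1+o(1)}\Lambda^{O(1)}$ with that of [13].*

*Remark 1.* The inner problem in (3) is the case with nodes $(t,i)$, edge weights $(A_t)_{ij}$, and weights $\mu_i$ on the edges leaving $o$. Then $m=O(n+\sum_t\operatorname{nnz}A_t)$. Observing only the first and last layers gives the classical bridge, that is, the scaling of a product of sparse matrices. Extra edges from $o$ and to $o'$ model creation and killing of mass. A sensor that misses particles with a known probability is modeled by two parallel nodes, of which one is observed.

*Remark 2.* The regularity assumption of [1] is not needed, and optimal dual variables need not exist. The measures $Q^*$ and $Q_\lambda$ agree on paths that avoid $S$, and the other paths have $Q^*$-mass at most $|\rho|$. By (1), $\|Q^*-Q_\lambda\|_1\le\sqrt{8\varepsilon}\,|\rho|$, so the same bound holds for every transport matrix.

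After dividing $R$ and $\rho$ by $|\rho|$, we assume that $|\rho|=1$ until the end of Section IV.

### A. Reduction to matrix scaling and duality

We cut every path at its observed nodes. Split each $v\in S$ into a sink $v^-$, which receives its incoming edges, and a source $v^+$, which emits its outgoing edges. Take two copies of the resulting graph and identify their nodes $v^-$. In the first copy, keep the edges on paths from $o$ to $S^-$. In the second, keep the edges on paths from $S^+$ to $S^-\cup\{o'\}$.

The result is an acyclic graph $G^\circ$ with at most $2m$ edges, sources $I=S^+\cup\{o\}$ and sinks $J=S^-\cup\{o'\}$. Let $K_{ij}$ be the total weight of its paths from $i$ to $j$, so that $K_{oo'}=0$. The matrix $K$ is never formed.

Call $P\ge0$ *feasible* if it vanishes wherever $K$ does, and if row $v^+$ and column $v^-$ both sum to $\rho_v$ for every $v\in S$. Cutting a feasible $Q$ produces such a matrix. Every feasible $P$ has entries at most $1$ and satisfies $1\le|P|\le2$. Let $P^*$ minimize $\mathcal D(P|K)$ over the feasible matrices.

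For $z\in\mathbb R^{I\cup J}$ with $z_o=z_{o'}=0$, define $P^z_{ij}=K_{ij}e^{z_i-z_j}$ and
$$\Phi(z)=|P^z|-\sum_{v\in S}\rho_v(z_{v^+}-z_{v^-})=\sum_{ij}\big(P^z_{ij}-P^*_{ij}(z_i-z_j)\big). \tag{6}$$
The Lagrangian dual function is $|K|-\Phi(z)$. There is no duality gap, because $\mathcal D(\cdot|K)$ is convex with compact sublevel sets. Since $\mathcal D(P^*|P^z)=\mathcal D(P^*|K)-|K|+\Phi(z)$, we obtain
$$\operatorname{gap}(z):=\Phi(z)-\inf\Phi=\mathcal D(P^*|P^z).$$

**Proposition 1.** *Let $r_v$ be the sum of row $v^+$ of $P^z$, and put $\lambda_v=z_{v^+}-z_{v^-}-\log r_v$. Then $\mathcal D(Q^*|Q_\lambda)\le\operatorname{gap}(z)$.*

*Proof.* Given a matrix $P$ with positive row sums $r_v$, define a measure $Q^P$ as follows. It equals $R$ on paths that avoid $S$. A path whose observed nodes are $v_1,\dots,v_k$ receives the mass
$$R(\gamma)\,\frac{P_{o v_1^-}}{K_{o v_1^-}}\prod_{l=1}^k\frac{P_{v_l^+v_{l+1}^-}}{r_{v_l}K_{v_l^+v_{l+1}^-}},\qquad v_{k+1}^-:=o'.$$
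Thus particles start according to row $o$ of $P$ and continue from each observed node according to its normalized row. For $P=P^z$ this measure is $Q_\lambda$.

For $P=P^*$, induction along a topological order shows that $Q^{P^*}[v]=\rho_v$ and that the segments from $i$ to $j$ carry mass $P^*_{ij}$. Summing the logarithmic ratios gives
$$\mathcal D(Q^{P^*}|Q_\lambda)=\mathcal D(P^*|P^z)-\mathcal D(\rho|r)\le\operatorname{gap}(z).$$
By (5), every feasible $Q$ satisfies $\mathcal D(Q|R)\ge\mathcal D(Q^{P^*}|R)-\operatorname{gap}(z)$. Letting the gap tend to zero shows that $Q^{P^*}=Q^*$. ∎

### B. Bounded potentials

From now on, $m$ and $B$ refer to $G^\circ$. By subdividing an edge, we may assume that $m$ exceeds both $\log(B/\varepsilon)$ and a large constant. This changes the cost by at most a power of $\Lambda$.

Put $B_1=m(B+1)$. There are at most $2^m$ paths, so $|K|\le e^{B_1}$ and every nonzero $K_{ij}$ is at least $e^{-B_1}$. Let $z^0$ equal $-B_1$ on $S^+$ and $B_1$ on $S^-$. Then $|P^{z^0}|\le1$, and the nonzero entries of $P^{z^0}$ are at least $e^{-3B_1}$. Hence $\operatorname{gap}(z^0)\le6B_1$. By (1),
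$$\operatorname{gap}(z)\le6B_1\quad\Longrightarrow\quad|P^z|\le\bar M:=12B_1+4. \tag{7}$$

**Lemma 1.** *Let $\Gamma=B_1+\log(4m^2\bar M/\varepsilon)$ and $Z=\lceil2m\Gamma\rceil$. There is $z^\circ$ with $\operatorname{gap}(z^\circ)\le\varepsilon/2$ and $\|z^\circ\|_\infty\le Z$.*

*Proof.* Take $z$ with gap at most $\varepsilon/4$. By (7), $K_{ij}>0$ implies $z_i-z_j<\Gamma$. Sort the coordinates of $z$, and shrink to length $\Gamma$ every longer interval between consecutive values, keeping the value $0$ fixed. When $K_{ij}>0$, the difference $z_i-z_j$ either is unchanged or increases and stays at most $-\Gamma$. By the last expression in (6), $\Phi$ increases by at most $m^2e^{B_1-\Gamma}\le\varepsilon/4$. ∎

## IV. Computation of Solutions via Minimum-Cost Flows

The potentials may have to move by a polynomial amount, so steps confined to a small $\ell_\infty$ ball make too little progress. We instead restrict only those differences $\delta_i-\delta_j$ that would inflate an entry of $P^z$, each according to the logarithm of that entry. On this large region we replace $P^z$ by a sparse matrix.

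### A. Two sparse models of a Markov chain

Fix $z$ and write $P=P^z$. Let $g(u)$ be the sum, over all paths from $u$ to a sink $j$, of the path weight times $e^{-z_j}$. For $e=(u,v)$, the numbers $q_e=a_eg(v)/g(u)$ are transition probabilities on $G^\circ$. Let $h_j(u)$ be the probability that this chain, started at $u$, ends at $j$. Then
$$P_{ij}=r_ih_j(i),\qquad r_i=e^{z_i}g(i).$$
Releasing mass $r_i$ at each source gives a flow whose source-to-sink matrix, or *endpoint matrix*, is $P$. This flow and $\Phi(z)$ are computed in $O(m)$ operations.

**Proposition 2.** *In $m\,\mathrm{polylog}\,m$ operations one can sample a directed graph $H$ that contains the nodes of $G^\circ$ and has $O(m\log m)$ arcs, with integer lengths between $0$ and $2+\max_e\log(1/q_e)$. For some $\alpha=O(\log m)$, with probability at least $0.9$, every non-sink $v$ and every sink $j$ satisfy*
$$\frac1\alpha\Big(1+\log\frac1{h_j(v)}\Big)\le\operatorname{dist}_H(v,j)\le\alpha\Big(1+\log\frac1{h_j(v)}\Big).$$

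*Proof.* See Appendix I. ∎

The lengths $\log(1/q_e)$ alone would not suffice, because $h_j(v)$ can be exponentially larger than the probability of any single path.

**Proposition 3.** *Let a positive flow on $G^\circ$ have endpoint matrix $P$ with $|P|\le\bar M$. Let $\theta,\tau\in(0,1)$, with $1/\theta$ and $\log(\bar M/\tau)$ at most $m^{O(1)}$. One can sample a matrix $\tilde P\ge0$ that has the same row and column sums as $P$ and satisfies $\mathbb E\tilde P=P$. With probability at least $0.9$, the cost and the number of nonzero entries are $m\cdot\mathrm{poly}(1/\theta,\log(m\bar M/\tau))$, and*
$$\Big|\sum_{ij}(\tilde P_{ij}-P_{ij})x_i\overline{x_j}\Big|\le\theta\sum_{ij}P_{ij}|x_i-x_j|^2+\tau \tag{8}$$
*for all $x\in\mathbb C^{I\cup J}$ with $\|x\|_\infty\le1$.*

*Proof.* See Appendix II. ∎

Proposition 3 adapts the sparsification of directed graphs and random walks developed in [17], [18]. We prove it in full because we need general acyclic graphs and an unbiased output.

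For $\delta\in\mathbb R^{I\cup J}$, write $t_{ij}=\delta_i-\delta_j$ and
$$V(\delta)=\sum_{ij}P_{ij}\min(1,t_{ij}^2).$$
The quadratic estimate (8) also controls nonlinear functions of the differences.

**Lemma 2.** *If (8) holds and $\psi$ is a Schwartz function, then for every $\delta$,*
$$\Big|\sum_{ij}(\tilde P_{ij}-P_{ij})\psi(t_{ij})\Big|\le C_\psi\big(\theta V(\delta)+\tau\big).$$

*Proof.* Apply (8) with $x_u=e^{\mathrm i\omega\delta_u}$. Then $x_i\overline{x_j}=e^{\mathrm i\omega t_{ij}}$ and $|x_i-x_j|^2\le(4+\omega^2)\min(1,t_{ij}^2)$. Write $\psi(t)=\int\hat\psi(\omega)e^{\mathrm i\omega t}d\omega$ and integrate, with $C_\psi=\int(4+\omega^2)|\hat\psi|\,d\omega$. ∎

### B. The flow step

Let $\tau=e^{-C_0\Lambda}$, where the constant $C_0$ is chosen in Lemma 3, and let $L=\log(\bar M/\tau)$. Let $\beta$ be the least power of two above $4\alpha(1+L)$. Put
$$\kappa=\alpha\beta=O(\Lambda^3),\qquad\theta=c/\kappa .$$
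Suppose that $\operatorname{gap}(z)\le6B_1$ and $\|z\|_\infty<Z+1$. Define $F(\delta)=\Phi(z+\delta)-\Phi(z)$.

*The region.* Put $\ell_{ij}=\log(\bar M/P_{ij})\ge0$ and $d_{ij}=\lceil\log(\bar M/r_i)\rceil+\operatorname{dist}_H(i,j)$. On the event of Proposition 2,
$$(1+\ell_{ij})/\alpha\le d_{ij}\le2\alpha(1+\ell_{ij}). \tag{9}$$
Let $\Omega$ be the set of all $\delta$ with $\delta_o=\delta_{o'}=0$ such that
$$\delta_i-\delta_j\le d_{ij}/\beta\quad(i\in I,\ j\in J),\qquad-\lceil Z+z_u\rceil\le\delta_u\le\lceil Z-z_u\rceil\quad(u\in I\cup J).$$
This set is convex and contains $0$. Every $\delta\in\Omega$ satisfies $\|z+\delta\|_\infty<Z+1$.

The region has a sparse description. Give each source $i$ of $H$ a new predecessor, joined to it by an arc of length $\lceil\log(\bar M/r_i)\rceil$, and let the predecessor carry the variable $\delta_i$. The first family of constraints holds exactly when $\delta$ extends to the other nodes so that $\delta_u-\delta_v\le\operatorname{length}(u,v)/\beta$ on every arc. One such extension is $\delta_u=\min_j(\delta_j+\operatorname{dist}_H(u,j)/\beta)$.

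*The objective.* Sample $\tilde P$ by Proposition 3, and obtain $W$ by deleting its entries of size at most $10m^2\tau$. Let $s$ be the least power of two above $1/\theta$, and let $k_0=\lceil\log_2(1/\tau)\rceil$. Consider the points
$$0\quad\text{and}\quad\pm2^k(1+l/s),\qquad-k_0\le k<k_0,\quad0\le l\le s,$$
that do not exceed $1$. Let $\chi$ interpolate $e^t-1$ linearly between them. Extend it as a constant on the left and linearly on the right.

The function $\chi$ is a constant plus a nonnegative combination of $O(sk_0)$ terms $(t-b)_+$. On an interval $[b,b']$ the interpolation error is at most $(b'-b)^2e^{b'}/8$. Hence
$$|\chi(t)-(e^t-1)|\le C\big(\theta\min(1,t^2)+\tau\big),\qquad t\le1. \tag{10}$$
Define
$$\tilde F(\delta)=\sum_{ij}W_{ij}\chi(t_{ij})-\sum_{v\in S}\rho_v(\delta_{v^+}-\delta_{v^-}),$$
with the coefficients of its linear terms and of its terms $(t_{ij}-b)_+$ rounded down to multiples of $4^{-k_0}$.

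After rescaling by powers of two, minimizing $\tilde F$ over $\Omega$ is a potential problem of size $m\Lambda^{O(1)}$ with integer data. The data have magnitude $e^{O(\Lambda)}$, because $|\log g|\le B_1+Z+1$ bounds all arc lengths by $O(Z)$.

> **Algorithm 1: Bridge computation by minimum-cost flows**
>
> Set $z\leftarrow z^0$. Repeat $\lceil C\kappa\Lambda\rceil$ times:
> 1. Compute the Markov chain of $P^z$.
> 2. Sample $H$ and $\tilde P$. Skip the iteration if the cost bound of Proposition 3 is exceeded.
> 3. Find a minimizer $\hat\delta$ of $\tilde F$ over $\Omega$.
> 4. If $\Phi(z+\hat\delta)<\Phi(z)$, set $z\leftarrow z+\hat\delta$.
>
> Return the vector $\lambda$ of Proposition 1.

### C. Convergence

**Lemma 3.** *If $C_0$ is large enough and $c$ is small enough, then with probability at least $0.7$ both (9) and the following bound hold:*
$$|\tilde F(\delta)-F(\delta)|\le\frac{V(\delta)}{240\kappa}+\frac{\varepsilon}{32\kappa},\qquad\delta\in\Omega. \tag{11}$$

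*Proof.* Call a pair $(i,j)$ *light* if $P_{ij}<\tau$. Since $\mathbb E\tilde P=P$, the light pairs have total $\tilde P$-mass at most $10m^2\tau$ with probability at least $0.9$. In that case $W$ vanishes on them. Assume this event and the events of Propositions 2 and 3.

Let $\delta\in\Omega$. By (9), $t_{ij}\le(1+\ell_{ij})/(2+2L)$. A pair that is not light has $\ell_{ij}\le L$, so $t_{ij}\le1$. A light pair with $P_{ij}>0$ has $t_{ij}\le\ell_{ij}/2$, so $P_{ij}e^{t_{ij}}\le\sqrt{\bar M\tau}$.

Fix a Schwartz function $\psi$ with $0\le\psi(t)\le e^t$ everywhere and $\psi(t)=e^t$ for $t\le1$. The nonlinear part of $F$ is $\sum P_{ij}(e^{t_{ij}}-1)$. We turn it into that of $\tilde F$ in four steps.

1. Replacing $e^t$ by $\psi(t)$ affects only light pairs. The error is at most $m^2\sqrt{\bar M\tau}$.
2. Replacing $P$ by $\tilde P$ causes an error of at most $C(\theta V+\tau)$, by Lemma 2 and $|\tilde P|=|P|$.
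3. Replacing $\tilde P$ by $W$ causes an error of at most $Cm^4\tau$.
4. On the support of $W$ we have $t_{ij}\le1$. By (10), replacing $\psi-1$ by $\chi$ causes an error of at most $C\theta\sum\tilde P_{ij}\min(1,t_{ij}^2)+C\bar M\tau$.

To bound the sum in step 4, apply Lemma 2 to $e^{-t^2}$:
$$\sum\tilde P_{ij}\min(1,t_{ij}^2)\le2\sum\tilde P_{ij}\big(1-e^{-t_{ij}^2}\big)\le C(V+\tau).$$
Finally, rounding changes each coefficient by at most $\tau^2$. On $\Omega$, each term $(t_{ij}-b)_+$ is at most $3/\tau$, and $\|\delta\|_\infty\le2Z+2$.

The total error is therefore at most $C\theta V+(C_0e^\Lambda)^C\sqrt\tau$, where $C$ does not depend on $C_0$. Since $\sqrt\tau=e^{-C_0\Lambda/2}$ and $\varepsilon\ge e^{-\Lambda}$, this gives (11). ∎

**Lemma 4.** *Suppose that (9) and (11) hold and that $\Delta:=\operatorname{gap}(z)\ge\varepsilon$. Then $F(\hat\delta)\le-\Delta/(4\kappa)$.*

*Proof.* We have $F\ge-\Delta$ everywhere. Also, for every $\delta$,
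$$F(\delta)-2F(\delta/2)=\sum_{ij}P_{ij}\big(e^{t_{ij}/2}-1\big)^2\ge V(\delta)/7. \tag{12}$$
By (11) and the optimality of $\hat\delta$,
$$F(\hat\delta)\le F(\delta)+\frac{V(\hat\delta)+V(\delta)}{240\kappa}+\frac{\Delta}{16\kappa},\qquad\delta\in\Omega. \tag{13}$$
First take $\delta=\hat\delta/2$, for which $V(\delta)\le V(\hat\delta)$. Combining (12) and (13) gives
$$\frac{V(\hat\delta)}7\le-F(\hat\delta)+2\big(F(\hat\delta)-F(\hat\delta/2)\big)\le\Delta+\frac{V(\hat\delta)}{60}+\frac\Delta8 .$$
Hence $V(\hat\delta)\le16\Delta$.

Next let $\delta^\circ=z^\circ-z$, with $z^\circ$ from Lemma 1. By (7), the entries of $P^{z^\circ}$ are at most $\bar M$. Therefore $\delta^\circ_i-\delta^\circ_j\le\ell_{ij}\le\alpha d_{ij}$, and so $\delta^\circ/\kappa\in\Omega$.

Since $F(\delta^\circ)\le-\Delta/2$, convexity gives $F(\delta^\circ/\kappa)\le-\Delta/(2\kappa)$. By (12), $V(\delta^\circ/\kappa)\le V(\delta^\circ)\le14\Delta$. Taking $\delta=\delta^\circ/\kappa$ in (13) yields
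$$F(\hat\delta)\le\Big(-\frac12+\frac18+\frac1{16}\Big)\frac\Delta\kappa\le-\frac{\Delta}{4\kappa}.\qquad∎$$

*Proof of Theorem 1.* The gap never increases, so the standing assumptions on $z$ hold throughout. While the gap is at least $\varepsilon$, each iteration multiplies it by at most $1-1/(4\kappa)$ with conditional probability at least $0.7$. The initial gap is at most $6B_1$, so $4\kappa\log(6B_1/\varepsilon)=O(\kappa\Lambda)$ successful iterations suffice. By a Chernoff bound, they occur with probability at least $1-e^{-\Lambda}$. Proposition 1 gives the stated accuracy. ∎

## V. Application to Source Identification

We return to (2), where the initial distribution is unknown. Let $m=n+\sum_t\operatorname{nnz}A_t$. Let $B\ge1$ bound $|\log|\rho||$ and the absolute logarithms of the nonzero transition probabilities.

### A. Estimation of the source

Call a trajectory *seen* if it visits an observed pair $(t,i)$, including pairs where the observed mass is zero. Let $\sigma_i$ be the probability that a particle starting in state $i$ is seen. One backward pass computes $\sigma$. States with $\sigma_i=0$ do not affect $f$, and we give them zero initial mass.

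We modify the proximal iteration of [1] so that it updates only the seen mass $\nu_i=\sigma_i\mu_i$. This is the normalization of the EM algorithm for emission tomography [23]. The analysis follows the alternating minimization argument of [22].

> **Algorithm 2: Source estimation**
>
> Set $k=\lceil2(1+\log n)/\varepsilon\rceil$, $\varepsilon'=\varepsilon/(10k)$ and $\nu^1_i=|\rho|/n$. For $l=1,\dots,k$:
> 1. Apply Algorithm 1 with accuracy $\varepsilon'$ and $\mu^l_i=\nu^l_i/\sigma_i$, obtaining $Q^l=Q_\lambda$.
> 2. Let $\nu^{l+1}_i$ be $\varepsilon'|\rho|/n$ plus the $Q^l$-mass of the seen trajectories that start in $i$.
>
> Return $\bar\mu=\frac1k\sum_l\mu^l$.

**Theorem 2.** *Assume that (2) is feasible. With probability at least $0.9$, Algorithm 2 returns $\bar\mu$ with*
$$f(\bar\mu)\le\mathcal J^*+\varepsilon|\rho| ,$$
*at a cost of $m\Lambda^{O(1)}/\varepsilon$ with the solver of [12].*

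*Proof.* Each call fails with probability at most $\varepsilon'$, so we may assume that all calls succeed. On unseen trajectories, both $Q^l$ and the exact minimizer equal the prior. We therefore restrict all measures to seen trajectories.

The restricted prior $R^\nu$ has initial marginal $\nu$, and its conditional laws given the initial state do not depend on $\nu$. Thus
$$\mathcal D(Q|R^\nu)=\mathcal J(Q)+\mathcal D(Q_0|\nu),\qquad\mathcal J(Q):=\mathcal D(Q|R^{Q_0}).$$
By (3), $\mathcal J^*$ is the infimum of $\mathcal J$ over feasible $Q$. Every such $Q$ has $|Q|\le|\rho|$.

Fix a feasible $Q$. By aggregation, followed by (5) and Theorem 1,
$$\begin{aligned}\mathcal D(Q_0|\nu^{l+1})&\le\mathcal D(Q|Q^l)+\varepsilon'|\rho|\\&\le\mathcal D(Q|R^{\nu^l})-f(\mu^l)+2\varepsilon'|\rho|\\&=\mathcal J(Q)+\mathcal D(Q_0|\nu^l)-f(\mu^l)+2\varepsilon'|\rho| .\end{aligned}$$
Sum over $l$ and use $\mathcal D(Q_0|\nu^1)\le(1+\log n)|\rho|$. The function $f$ is convex, being a partial minimum of a jointly convex function. Hence
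$$f(\bar\mu)\le\mathcal J(Q)+\Big(\frac{1+\log n}{k}+2\varepsilon'\Big)|\rho|\le\mathcal J(Q)+\varepsilon|\rho| .$$
For the cost, (1) gives $\varepsilon'|\rho|/n\le\nu^l_i\le5|\rho|$. Every positive $\sigma_i$ is at least $e^{-BT}$. Thus $|\log\mu^l_i|\le e^{O(\Lambda)}$, and each call costs $m\Lambda^{O(1)}$. ∎

The number of outer steps depends neither on the horizon nor on observability. One further call of Algorithm 1 gives the transport matrices for $\bar\mu$.

### B. Hardness of high accuracy

**Theorem 3.** *Let $N$ be a real matrix with $d$ columns, each of $\ell_1$-norm at most $1$, and with no zero rows. Suppose that $Nx=b$ has a solution in $[0,1]^d$. In linear time one can construct a feasible instance of (2), with $T=1$ and $m=O(d+\operatorname{nnz}N)$, that has the following property. For $\varepsilon\le1/2$, every $\mu$ with $f(\mu)\le\mathcal J^*+\varepsilon|\rho|$ yields $x\in[0,1]^d$ with*
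$$\|Nx-b\|_1\le12d\sqrt\varepsilon .$$

*Proof.* Split $N=N^+-N^-$ into its positive and negative parts, and put
$$\hat N=\begin{bmatrix}N^+&N^-\\ I&I\end{bmatrix},\qquad y=\begin{bmatrix}b+N^-\mathbf 1\\ \mathbf 1\end{bmatrix}.$$
A solution $x^*$ gives $y=\hat N(x^*,\mathbf 1-x^*)$. The column sums $s_l$ of $\hat N$ lie in $[1,2]$, so $y\ge0$ and $|y|\le2d$.

Create an unobserved state for each column of $\hat N$ and an observed absorbing state for each row. Column $l$ moves to row $i$ with probability $\hat N_{il}/s_l$. The observations are $0$ at time $0$ and $y$ at time $1$. Then $\mathcal J^*=0$.

Given $\mu$, put $w_l=\mu_l/s_l$ on the column states. Aggregation gives $\mathcal D(y|\hat Nw)\le f(\mu)\le\varepsilon|y|$. By (1), $\|\hat Nw-y\|_1\le6d\sqrt\varepsilon$.

Write $w=(x,x')$, and let $e_1$ and $e_2=x+x'-\mathbf 1$ be the two blocks of $\hat Nw-y$. Then $Nx-b=e_1-N^-e_2$. Truncating the entries of $x$ at $1$ moves $x$ by at most $\|e_2\|_1$. The final residual is at most $\|e_1\|_1+2\|e_2\|_1\le12d\sqrt\varepsilon$. ∎

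An algorithm of cost $m\Lambda^{O(1)}$ for the unknown source would therefore solve bounded linear programs, including general sparse linear systems, in nearly linear time. To our knowledge, no such algorithm exists at present.

## VI. Conclusion

Up to logarithmic factors, a Schrödinger bridge with a given prior costs as much as one forward–backward sweep, whatever the pattern of observations. An unknown source changes the complexity: moderate accuracy remains nearly linear, while high accuracy is as hard as linear programming.

These results are asymptotic. The logarithmic factors are large, and we make no claim about performance on networks of laboratory size. The observations are also assumed to be consistent. It remains open whether nearly linear time is possible with arbitrary convex penalties on the node masses, such as capacity constraints or general noise models.

## Appendix I: Proof of Proposition 2

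Let $k=\lceil C\log m\rceil$. Independently for each $l\le k$ and each non-sink $u$, sample an outgoing edge $e_l(u)$ with probabilities $q$. These are random maps of the kind used in coupling from the past [21].

The graph $H$ consists of $G^\circ$ and $k$ further copies of its node set, with the following arcs.

- Every edge $e$ of $G^\circ$ is kept, with length $1+\lceil\log(1/q_e)\rceil$.
- Copy $l$ contains the edges $e_l(u)$, with length $0$.
- Every node is joined to each of its copies by an arc of length $1$, and back by an arc of length $0$.

Since $G^\circ$ is acyclic, the path followed in one copy from a given node has the law of the chain. Fix a non-sink $v$ and a sink $j$, and write $h=h_j$. If $h(v)=0$, then $j$ is unreachable from $v$ in $H$. We therefore assume that $h(v)>0$. There are at most $4m^2$ pairs $(v,j)$.

*Lower bound.* A shortest path from $v$ to $j$ in $H$ projects to a path $\gamma$ in $G^\circ$. It divides $\gamma$ into $s\ge1$ segments, each of which is a single original edge or a nonempty run inside one copy. For fixed $\gamma$ and $s$, there are at most $(m(k+1))^s$ such labeled divisions.

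A division is present in $H$ with probability $\prod q_e$, where the product runs over the edges assigned to copies. Its length is at least $s+\sum\log(1/q_e)$, where the sum runs over the other edges. With $\xi=\log(2m(k+1))\ge1$, it follows that
$$\mathbb E\,e^{-\xi\operatorname{dist}_H(v,j)}\le\sum_{\gamma:v\to j}\ \prod_{e\in\gamma}q_e\ \sum_{s\ge1}\big(m(k+1)e^{-\xi}\big)^s=h(v).$$
By Markov's inequality, with probability at least $0.95$ all pairs satisfy
$$\log(1/h(v))\le\xi\operatorname{dist}_H(v,j)+\log(80m^2).$$
Since $\operatorname{dist}_H(v,j)\ge1$, the lower bound follows.

*Upper bound.* If $h(v)>1/2$, then some copy leads from $v$ to $j$ with probability at least $1-2^{-k}$. In that case the distance is $1$.

Suppose now that $h(v)\le1/2$. Call an edge $e=(u,u')$ a *jump* if
$$h(u')\ge2h(v)\qquad\text{and}\qquad q_eh(u')\ge h(v)/(2m).$$
Run the chain from $v$ until it first reaches a sink, a node where $h\ge2h(v)$, or the tail of a jump. Since $h$ is harmonic, its expected value at the stopping node is $h(v)$. There are three cases.

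1. The chain stops at a node where $h\ge2h(v)$. Its last edge $e=(u,u')$ is not a jump, so $q_eh(u')<h(v)/(2m)$. Summing over edges, this case contributes at most $h(v)/2$.
2. The chain stops at a sink where $h<2h(v)\le1$. There $h=0$.
3. The chain stops at the tail of a jump, where $h<2h(v)$.

The third case must therefore have probability at least $1/4$. So, with probability at least $1-(3/4)^k$, some copy leads from $v$ to the tail of a jump. Following that copy and then the jump, we reach a node $u'$ with $h(u')\ge2h(v)$ along a path of length at most
$$3+\log(2m)+\log\big(h(u')/h(v)\big).$$
With probability at least $0.95$, the required copies exist for all pairs at once. Repeat the step until $h>1/2$, which happens after at most $\log_2(1/h(v))$ steps. The last terms telescope, and we obtain
$$\operatorname{dist}_H(v,j)\le1+\big(3+\log(2m)\big)\log_2\frac1{h(v)}+\log\frac1{h(v)}.\qquad∎$$

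## Appendix II: Proof of Proposition 3

For arc weights $w$ and a complex function $X$ on the nodes, put
$$\mathcal E_w(X)=\sum_{(u,v)}w_{uv}|X_u-X_v|^2 .$$
Say that $\tilde w$ is *$(\theta,\eta)$-close* to $w$ if the two have the same incoming and outgoing weight at every node, and
$$\Big|\sum_{(u,v)}(\tilde w_{uv}-w_{uv})X_u\overline{Y_v}\Big|\le\theta\big(\mathcal E_w(X)+\mathcal E_w(Y)\big)+\eta$$
whenever $\|X\|_\infty,\|Y\|_\infty\le1$. If $w$ is a sum of pieces and each piece is replaced by a close one, then the sums are close, with the same $\theta$ and with the errors $\eta$ added. Taking $Y=X$ gives
$$|\mathcal E_{\tilde w}(X)-\mathcal E_w(X)|\le4\theta\mathcal E_w(X)+2\eta. \tag{14}$$

The first lemma shows that the error does not grow with the length of the paths.

**Lemma 5.** *Let $w$ and $\tilde w$ be flows on a common acyclic graph, with endpoint matrices $P$ and $\tilde P$. Suppose that $\tilde w$ is $(\theta,\eta)$-close to $w$, with $\theta\le1/8$. Then for $\|x\|_\infty\le1$,*
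$$D:=\Big|\sum_{ij}(\tilde P_{ij}-P_{ij})x_i\overline{x_j}\Big|\le6\theta\mathcal E_P(x)+3\eta .$$

*Proof.* Let $X=Y=x$ on the sources and sinks. At an interior node $v$, let $Y_v$ be the expected value of $x$ at the end of the forward walk of $w$. Let $X_v$ be its expected value at the end of the backward walk of $\tilde w$. Write $w_v$ for the common throughput.

Grouping the arcs by head in the first sum and by tail in the second gives
$$\begin{aligned}\sum\tilde w_{uv}X_u\overline{Y_v}&=\sum_{v\text{ interior}}w_vX_v\overline{Y_v}+\sum_{ij}\tilde P_{ij}x_i\overline{x_j},\\ \sum w_{uv}X_u\overline{Y_v}&=\sum_{v\text{ interior}}w_vX_v\overline{Y_v}+\sum_{ij}P_{ij}x_i\overline{x_j}.\end{aligned}$$
Thus $D\le\theta(\mathcal E_w(X)+\mathcal E_w(Y))+\eta$.

Expanding the squares and grouping in the same way gives $\mathcal E_w(Y)=\mathcal E_P(x)$ and $\mathcal E_{\tilde w}(X)=\mathcal E_{\tilde P}(x)$. The matrices have equal row and column sums, so $\mathcal E_{\tilde P}(x)\le\mathcal E_P(x)+2D$. By (14),
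$$\mathcal E_w(X)\le2\mathcal E_P(x)+4D+4\eta .$$
Therefore $D\le\theta(3\mathcal E_P(x)+4D+4\eta)+\eta$, which implies the claim. ∎

A *piece* is a set of weighted arcs from a set of tails to a disjoint set of heads. Let $d_u$ be its total weight at $u$. Call the piece *$\zeta$-mixing* if
$$\min_y\sum_ud_u|X_u-y|^2\le\zeta\,\mathcal E_w(X)\qquad\text{for all }X.$$
A *rounding* of the piece is a random nonnegative weighting with the same node weights $d$ and with mean $w$.

**Lemma 6.** *For a $\zeta$-mixing piece with $m^{O(1)}$ nodes, the average of $O(\zeta^2\theta^{-2}\log m)$ independent roundings is $(\theta,0)$-close to it, with probability at least $1-m^{-C}$ for any prescribed $C$.*

*Proof.* Divide entry $(u,v)$ by $\sqrt{d_ud_v}$. By the Cauchy–Schwarz inequality, both $w$ and every rounding then have operator norm at most $1$. By (G4), the normalized error of the average has norm at most $\theta/\zeta$ with the stated probability.

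The error has zero row and column sums, so constants can be subtracted from $X$ and from $Y$. The bilinear error is thus at most $(\theta/\zeta)\sqrt{\zeta\mathcal E_w(X)\cdot\zeta\mathcal E_w(Y)}$. ∎

We use two roundings. Each has at most as many arcs as the piece has nodes.

*Rotation.* A product piece $w_{uv}=d_ud_v/|w|$ is $1$-mixing, as one sees by taking $y$ to be the weighted mean of $X$ over the tails. Divide a circle of length $|w|$ into intervals of lengths $d_u$ for the tails, and a second such circle into intervals for the heads. Rotate one circle uniformly at random, and give $(u,v)$ the length of the overlap. The cost is nearly linear in the number of nodes.

*Cycle cancelling* [19]. Insert the arcs of the piece into a forest, one at a time. When an arc closes a cycle, color the cycle alternately, and let $a$ and $b$ be the least weights of the two colors. With probability $b/(a+b)$, subtract $a$ from the first color and add it to the second. Otherwise move $b$ in the opposite direction. Then delete an arc of weight zero. Node weights and expectations are preserved, and dynamic trees [20] give logarithmic cost per arc.

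*Construction.* Subdivide every edge of $G^\circ$ by a new node, called a *port*. Attach a port before each source and after each sink, and regard these as the new sources and sinks. Order the nodes of $G^\circ$ topologically. At stage $l=0,1,\dots$, divide them into blocks of $2^l$ consecutive nodes.

Put $\theta_0=c\theta/\log m$ and $\eta_0=\tau/m^C$. Each stage has two steps, and parallel arcs are merged throughout.

*Step 1: elimination.* At stage $0$, eliminate the nodes of $G^\circ$. At a later stage, eliminate the ports of the edges that go from the first half of a block to its second half. To eliminate a node means to replace its incident arcs by the product piece from its predecessors to its successors.

By induction, after stage $l$ every arc goes from a port entering a block to a port leaving the same block. In particular, no arc joins two nodes eliminated at the next stage. Indeed, a port entering a first half is not eliminated, and neither is a port leaving a second half.

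Exact elimination preserves the endpoint matrix. We do not form the product pieces. Instead, we replace each by an average of rotations, using Lemma 6 with accuracy $\theta_0$. The number of arcs grows by a factor $O(\theta_0^{-2}\log m)$.

*Step 2: sparsification.* In each block, replace the arcs of weight below $\eta_0$ by one cycle-cancelling rounding. This causes an additive error of at most twice their total weight.

Group the other arcs by block and by weight within a factor of two. There are $O(\log(\bar M/\eta_0))$ weight classes. Regard the disjoint union of the groups as an unweighted graph. While it has more than $m$ edges, and for at most $O(\log m)$ rounds, apply (G2) with $\varphi=c/\log^3m$ and remove the edges inside each part as a piece. With high probability, each round removes at least half of the edges. The arcs that remain at the end are kept unchanged.

By (G3), every piece is $(4/\varphi^2)$-mixing. Replace it by an average of cycle-cancelling roundings, using Lemma 6 with accuracy $\theta_0$.

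Each of the $O(m)$ ports belongs to at most two blocks, and to one piece for each block, weight class and round. So after Step 2 there are $m\cdot\mathrm{poly}(1/\theta,\log(m\bar M/\tau))$ arcs, and this bound does not grow from one stage to the next. After $O(\log m)$ stages there is a single block, and its arcs form the matrix $\tilde P$.

*Unbiasedness.* All steps preserve the throughputs of the surviving nodes, and hence the row and column sums of the endpoint matrix. The mass of a path is the product of its arc weights divided by the throughputs of its interior nodes. A path meets the blocks in increasing order, so it uses at most one arc from each block.

Given the pieces, different blocks are rounded independently, and every arc keeps its weight in expectation. Each step therefore preserves the expected endpoint matrix, whether or not the decomposition succeeds. Hence $\mathbb E\tilde P=P$.

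*Accuracy.* With probability at least $0.9$, all applications of (G2) and Lemma 6 succeed. Each step then replaces a flow by a $(\theta_0,\eta_1)$-close one, where $\eta_1=c\tau/\log m$.

Fix $x$, and let $\mathcal E_k$ be the energy of $x$ for the endpoint matrix after $k$ steps. By Lemma 5, the next step changes $\sum P_{ij}x_i\overline{x_j}$ by at most $6\theta_0\mathcal E_k+3\eta_1$. Consequently,
$$\mathcal E_{k+1}\le(1+12\theta_0)\mathcal E_k+6\eta_1 .$$
There are $O(\log m)$ steps, so for small $c$ we have $\mathcal E_k\le2\mathcal E_0+\tau$ throughout. Summing the changes gives (8). ∎
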